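\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Radial solutions for higher powers of the Laplacian]{Uniqueness and nonuniqueness of radial solutions\\ for higher powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frank, Lenzmann and Silvestre proved for $0<s<1$ that a bounded radial solution of
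$$(-\Delta)^su+Vu=0\quad\text{in }\R^N$$
which vanishes at infinity is determined by $u(0)$, if $V$ is radial, non-decreasing, bounded and H\"older continuous. We extend their theorem to all $s\le3$ in every dimension, and to all $s>0$ in dimensions $N\le24$. Neither decay of $u$ nor continuity of $V$ is needed. For non-positive potentials we find the optimal range: the theorem holds in every dimension if and only if $s\le4$. In the plane, we show that radial eigenvalues remain simple when $(-\Delta)^s$ is replaced by any non-negative, strictly increasing and unbounded function of $-\Delta$.
\end{abstract}

\maketitle

\section{Introduction and Overview on Main Results}

This paper is concerned with radial solutions of the linear equation
\begin{equation}\label{eq:lin}
(-\Delta)^su+Vu=0\quad\text{in }\R^N,
\end{equation}
where $V=V(|x|)$ is non-decreasing. For $s=1$, such a solution is determined by its value at the origin because it solves an ordinary differential equation of second order. Frank, Lenzmann and Silvestre \cite[Theorem 1]{FLS} found a nonlocal substitute for this fact. If $0<s<1$, and if $V$ is bounded and H\"older continuous with exponent larger than $\max\{0,1-2s\}$, then every bounded radial solution that vanishes at infinity satisfies
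\begin{equation}\label{eq:U}
u(0)=0\quad\Longrightarrow\quad u\equiv0.
\end{equation}

We ask for which $s>0$ this implication is true. When $s>1$, the extension problem used in \cite{FLS} is no longer available. Nor is \eqref{eq:U} a local fact for integers $s\ge2$, since the regular radial solutions near the origin then form a space of dimension $s$. Our results are as follows.

\subsection*{Radial Uniqueness Beyond $s=1$}
We prove \eqref{eq:U} whenever $s\le3$, or $N\le24$, or $s\ge N/2-3$. If $V\le0$, we prove it for all $s\le4$ as well. The potential may be discontinuous, and a bounded solution need not decay. For solutions of finite energy, $V$ may be unbounded, or equal to $+\infty$ outside a ball.

\subsection*{Failure of Uniqueness for $s>4$}
For every $s>4$ and all large $N$, we give a non-positive, non-decreasing Lipschitz potential for which \eqref{eq:lin} has three independent bounded radial solutions vanishing at infinity. So $s=4$ is the exact threshold for a dimension-free result with $V\le0$. A concrete counterexample occurs for $(-\Delta)^{11}$ in $\R^{44}$.

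\subsection*{General Symbols in the Plane}
For $N=2$, the homogeneity of the operator plays no role. We prove simplicity of radial eigenvalues for arbitrary increasing symbols.

\subsection*{Sketch of Main Ideas}
In the variable $y=\log r$, the operator $r^{2s}(-\Delta)^s$ acts on radial functions as a Fourier multiplier, whose symbol $m$ is a quotient of Gamma functions. The condition $u(0)=0$ allows us to work with $r^{-\gamma}u$ for some $\gamma>0$, that is, to the right of the zero of $m$ at the origin. We compare $u$ with its inward dilations, which lower a weighted potential energy because $V$ is monotone. This shows that a certain quadratic form is non-positive at $u$. Bounds on the argument of $m$ show that the same form is positive definite. In the opposite direction, if the argument of $m$ makes more than a full turn, then a Wiener--Hopf index jumps from $1$ to $3$, and additional solutions appear.

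The diagonalization by the Mellin transform goes back to work on Hardy inequalities \cite{He,Ya}; for related weighted positivity results see \cite{Ei,ChSi}. The use of a causal multiplier to correct the argument of a symbol is borrowed from stability theory for feedback systems \cite{ZF}.

\subsection*{Review of Known Results}
The proof in \cite{FLS} rests on the Caffarelli--Silvestre extension \cite{CS} and on a monotonicity formula of Cabr\'e and Sire \cite{CaSi}. Our multiplier inequality plays the role of that formula. For the Dirichlet problem in a ball, simplicity of radial eigenvalues was shown in \cite{DFW} for $V=0$, and in \cite{FW2} for the second eigenvalue and non-decreasing $V$. The closest recent result is due to Fall and Weth \cite{FW3}. They prove \eqref{eq:U} in balls, and simplicity in balls and annuli, for non-decreasing potentials that are H\"older and absolutely continuous. All these works assume $s\le1$, and we are not aware of a version of \eqref{eq:U} for non-integer $s>1$.

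The nonlinear theorems of \cite{FLS} on ground states have been developed further in, e.\,g., \cite{FW1,JZZ}. They are not our subject here.

\subsection*{Plan of the Paper}
Section \ref{sec:results} states the results. In Section \ref{sec:symbol} we study the symbol $m$ and choose the multiplier. Sections \ref{sec:thm1}, \ref{sec:thm2} and \ref{sec:thm3} contain the proofs of the three theorems. Two regularity facts are recorded in the appendix.

\subsection*{Notation and Conventions}
We put
$$T=(-\Delta)^s,\qquad n=N/2-s,\qquad r=|x|=e^y,\qquad \Lambda=r\partial_r=\partial_y.$$
A radial function is regarded as a function of $x$, $r$ or $y$, as convenient. Solutions are taken to be real-valued. On the line we use $\widehat w(\tau)=\int we^{-i\tau y}\,dy$, and $\langle\cdot,\cdot\rangle$ is the pairing with respect to $dy$. The letters $c,C$ denote positive constants that may change from line to line.

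\section{Main Results}\label{sec:results}

Throughout, the potential satisfies the following condition.
\begin{enumerate}
\item[(V)] $V:[0,\infty)\to(-\infty,+\infty]$ is non-decreasing and finite near $0$.
\end{enumerate}
By a \emph{solution} of \eqref{eq:lin} we mean a function of one of two types.
\begin{enumerate}
\item[(a)] $V$ is bounded, $u\in L^\infty(\R^N)$, and \eqref{eq:lin} holds in the sense of distributions.
\item[(b)] $u$ belongs to the form domain $\{f\in H^s(\R^N):\int V_+f^2\,dx<\infty\}$, and \eqref{eq:lin} holds when tested against this space.
\end{enumerate}
In both cases $u$ is continuous near the origin, by Lemma \ref{lem:reg}.

\begin{thm}[Uniqueness]\label{thm:1}
Let $N\ge1$ and $s>0$, and let $V$ satisfy {\rm(V)}. Assume one of the following.
\begin{enumerate}
\item[(i)] $s\le3$, or $N\le24$, or $s\ge N/2-3$.
\item[(ii)] $s\le4$ and $V\le0$.
\end{enumerate}
Then every radial solution of \eqref{eq:lin} with $u(0)=0$ vanishes identically.
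\end{thm}

Applying the theorem to $V-E$ gives a spectral statement.

\begin{cor}
Under assumption {\rm(i)}, every eigenvalue of the form sum $(-\Delta)^s+V$ on radial functions is simple. This includes the exterior Dirichlet problem in a ball, for which $V=+\infty$ outside the ball.
\end{cor}

There is also a nonlinear consequence. Reductions of this kind were used for $s<1$ in \cite{CGHMV,AL}.

\begin{cor}
Let $F:\R\to\R$ be convex. Assume {\rm(i)}, or assume that $s\le4$ and $F$ is non-decreasing. Then two bounded, radial and non-increasing solutions of $(-\Delta)^su=F(u)$ in $\R^N$ coincide if they agree at the origin.
\end{cor}

\begin{proof}
The difference of two such solutions $u_1,u_2$ solves \eqref{eq:lin} with
$$V=-\int_0^1F'(\theta u_1+(1-\theta)u_2)\,d\theta,$$
where $F'$ is the right derivative. This potential is bounded and non-decreasing, and it is non-positive if $F$ is non-decreasing.
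\end{proof}

Our second theorem shows that some restriction on $(N,s)$ is necessary, and that the bound $s\le4$ in (ii) is optimal.

\begin{thm}[Nonuniqueness]\label{thm:2}
Suppose that $s>4$ and $N$ is sufficiently large depending on $s$, or that $11\le s\le N/2-11$. Then there is $g>0$ such that, for
$$V(r)=-g\min\{1,r^{-2s}\},$$
the bounded radial solutions of \eqref{eq:lin} that tend to zero at infinity form a space of dimension at least three. In particular, \eqref{eq:U} fails.
\end{thm}

\begin{remarks*}
1.) By Theorems \ref{thm:1} and \ref{thm:2}, the implication \eqref{eq:U} holds for all $N$ and all non-positive $V$ satisfying (V) if and only if $s\le4$.

2.) For potentials of arbitrary sign we fall short of this equivalence in one case, namely $3<s\le4$, $N\ge25$ and $\lim_{r\to\infty}V(r)>0$.

3.) The smallest dimension in which \eqref{eq:U} fails for some $s$ lies between $25$ and $44$. We do not determine it.
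\end{remarks*}

Finally, we consider general kinetic energies in two dimensions.

\begin{thm}[General symbols]\label{thm:3}
Let $\Phi:[0,\infty)\to[0,\infty)$ be strictly increasing and unbounded, and let $V$ satisfy {\rm(V)}. Then every eigenvalue of the form sum $\Phi(-\Delta)+V$ on radial functions in $\R^2$ is simple. Moreover, every radial eigenfunction satisfies
$$\liminf_{r\to0}\Big|\frac1{\pi r^2}\int_{|x|<r}u\,dx\Big|>0.$$
\end{thm}

\section{The Mellin Symbol and the Choice of Multiplier}\label{sec:symbol}

\subsection{Preliminaries}
For $-N<\Re z<2s$, the formula for the Fourier transform of a power gives $Tr^z=m(z)r^{z-2s}$ in $\R^N\setminus\{0\}$, where
\begin{equation}\label{eq:m}
m(z)=4^s\frac{\Gamma(s-\frac z2)\,\Gamma(n+s+\frac z2)}{\Gamma(-\frac z2)\,\Gamma(n+\frac z2)}=m(2s-N-z).
\end{equation}
Let $\widetilde f(z)=\int fr^{-z}\,dy$ denote the Mellin transform. Pairing $Tf$ with $r^{2s-N-z}$ in $\R^N$, we obtain
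\begin{equation}\label{eq:mellin}
(r^{2s}Tf)^\sim(z)=m(z)\widetilde f(z)
\end{equation}
for radial $f\in C_c^\infty(\R^N\setminus\{0\})$.

Let $-N<\gamma<2s$. If $f\in C_c^\infty(\R^N)$ is radial, then $Tf$ is smooth and $\Lambda^kTf=O(r^{-N-2s})$ at infinity for all $k$. Thus $r^{2s-\gamma}Tf$ is a Schwartz function of $y$. Furthermore, by Stirling's expansion, $\tau\mapsto m(\gamma+i\tau)$ is a smooth classical symbol with
\begin{equation}\label{eq:stirling}
m(\gamma+i\tau)=|\tau|^{2s}+O(|\tau|^{2s-1})\quad\text{as }|\tau|\to\infty.
\end{equation}

To describe the argument of $m$, fix $t>0$ and let $L(\xi)=\Im\log\Gamma(\xi+it)$ for $\xi\ge0$. Then
$$L(\xi+1)-L(\xi)=\arctan\frac t\xi,\qquad L'(\xi)=\sum_{k\ge0}\frac t{(\xi+k)^2+t^2}.$$
Hence $L$ is concave, and
\begin{equation}\label{eq:Lprime}
0<L'(\xi)\le C\min\{t,1\}\quad\text{for }\xi\ge\tfrac12.
\end{equation}
By concavity, the quantity
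$$R(\xi;\lambda,\mu)=L(\xi+\lambda)+L(\xi+\mu)-L(\xi)-L(\xi+\lambda+\mu)$$
is non-negative and non-decreasing in $\lambda,\mu\ge0$. It is symmetric in $\lambda$ and $\mu$. For an integer $k\ge1$, maximizing each term over $t$ gives
\begin{equation}\label{eq:Rbound}
R(1;k,\mu)=\sum_{j=1}^k\Big(\arctan\frac tj-\arctan\frac t{j+\mu}\Big)\le\sum_{j=1}^k\arcsin\frac\mu{\mu+2j}.
\end{equation}

\subsection{Positivity of the Symbol}
The restrictions on $N$ and $s$ enter the proof of Theorem \ref{thm:1} only through the next lemma.

\begin{lemma}\label{lem:symbol}
Assume {\rm(i)} or $s\le4$. Then there are $\gamma\in(0,2s)$, $a\ge s$, $a_0>s$ and $b\ge0$ such that
$$B(\tau)=i\tau+a+\frac b{a_0+i\tau},\qquad q(\tau)=-\Re\big(m(\gamma+i\tau)\overline{B(\tau)}\big)$$
have the following properties.
\begin{enumerate}
\item $q>0$ almost everywhere. If $s>1/2$, then $q(\tau)\ge c|\tau|^{2s}$ for large $|\tau|$.
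\item $b=0$ if {\rm(i)} holds.
\item If $\gamma\ge2$, then $b=0$ and $2s-2\gamma-N=-2$. If $\gamma$ is an even integer, then $m$ has a double zero at $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=\gamma+i\tau$. There are three cases.

\subsubsection*{Case $N=1$ and $s\le1/2$}
Take $\gamma=a=s$ and $b=0$. The reflection and duplication formulas give
$$m(z)\bar z=-\pi^{-1}|\Gamma(1+z)|^2(\sin\pi s+i\sinh\pi\tau).$$
Since $\overline B=\bar z$, we have $q>0$.

\subsubsection*{Case $s>|N-2|/2$}
Take $\gamma=s+1-N/2\in(0,2s)$, $a=s$ and $b=0$. Then $n+z/2=1-\bar z/2$, so that
$$m(z)=-4^{s-1}\Big|\frac{\Gamma(s-z/2)}{\Gamma(1-z/2)}\Big|^2z(2s-\bar z).$$
Therefore
$$q(\tau)=4^{s-1}s\,\Big|\frac{\Gamma(s-z/2)}{\Gamma(1-z/2)}\Big|^2\big(\gamma(2s-\gamma)+\tau^2\big).$$
All assertions follow from these two formulas.

\subsubsection*{Case $n\ge1$}
Take $\gamma=2\sigma$, where $0<\sigma<\frac12\min\{s,1\}$ will be small. Since $q$ is even, we may assume $\tau=2t>0$. We use $1/\Gamma(-z/2)=-(z/2)/\Gamma(1-z/2)$ in \eqref{eq:m} and find
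\begin{equation}\label{eq:qsin}
q=|mB|\sin\Big(\Theta_\sigma+\arctan\frac\sigma t\Big),
\end{equation}
where
$$\Theta_\sigma=\arg B+L(s-\sigma)-L(1-\sigma)+L(n+\sigma)-L(n+s+\sigma).$$
We choose $B$ as follows.
\begin{itemize}
\item If (i) holds and $1\le s\le n$, let $B=i\tau+2(n+\sigma)$. Then
$$\Theta_\sigma=R(1-\sigma;s-1,n+2\sigma).$$
\item If (i) holds and $s\notin[1,n]$, let $B=i\tau+2(s-\sigma)$. Then
$$\Theta_\sigma=R(1-\sigma;n-1+2\sigma,s).$$
\item If (i) fails, then $3<s\le4$ and $n>3$. Let $B=(a_1+i\tau)(a_2+i\tau)/(a_0+i\tau)$ with
$$a_0=2(s-1-\sigma),\qquad a_1=2(n+\sigma),\qquad a_2=2(n+s-1+\sigma).$$
Here $s<a_0<a_1<a_2$. So $B$ has the required form, with $a=a_1+a_2-a_0$ and $b=(a_1-a_0)(a_2-a_0)$. Moreover,
$$\Theta_\sigma=R(1-\sigma;s-2,n+2\sigma).$$
\end{itemize}
In each case $\Theta_\sigma\ge0$. We write $\Theta_0=R(1;\lambda,\mu)$ and claim that
\begin{equation}\label{eq:sup}
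\sup_{t>0}\Theta_0<\pi.
\end{equation}
If $\min\{s,n\}\le3$, or if (i) fails, then $\min\{\lambda,\mu\}\le2$, and we apply \eqref{eq:Rbound} with $k=2$. Otherwise $N\le24$, $\lambda=\min\{s,n\}-1\le5$ and $\lambda+\mu\le11$. Monotonicity of $R$ and concavity of $L$ then give
$$\Theta_0\le R(1;\lambda,11-\lambda)\le R(1;5,6)\le\sum_{j=1}^5\arcsin\frac3{3+j}.$$
The first two terms add up to less than $\pi/2$, since $(3/4)^2+(3/5)^2<1$. Each of the other three is at most $\pi/6$. This proves \eqref{eq:sup}.

By \eqref{eq:Lprime}, we have $\Theta_\sigma\le Ct$ and $|\Theta_\sigma-\Theta_0|\le C\sigma$, with $C$ independent of $t$ and $\sigma$. Put $t_0=\pi/(4C)$. The angle in \eqref{eq:qsin} is at most $3\pi/4$ for $t\le t_0$, and at most $\sup\Theta_0+C\sigma+\sigma/t_0$ for $t\ge t_0$. For small $\sigma$ it therefore lies between $\arctan(\sigma/t)$ and a constant smaller than $\pi$. Thus $q>0$, and $q\ge c|mB|/t\ge c|\tau|^{2s}$ for large $t$.
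\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

\subsection{Preliminaries}
Let $\gamma$, $B$ and $q$ be as in Lemma \ref{lem:symbol}. Note that $b>0$ occurs only if $V\le0$. We denote by $A$ and $B$ the Fourier multipliers on $\R$ with symbols $m(\gamma+i\tau)$ and $B(\tau)$.

If $\gamma\ge2$, we have to keep track of finitely many Taylor coefficients. Fix a radial $\zeta\in C_c^\infty(\R^N)$ that equals $1$ near the origin and on whose support $V$ is bounded. Let
$$\cP=\operatorname{span}\{r^{2j}:2\le2j\le\gamma\},\qquad\Pi(z)=\prod_{2\le2j\le\gamma}(z-2j).$$
For $\gamma<2$ this means $\cP=\{0\}$ and $\Pi=1$. We define
$$X^\theta=\{f=\zeta P+r^\gamma w:\ P\in\cP,\ w\in H^\theta(\R)\},\qquad\|f\|_\theta=|P|+\|w\|_{H^\theta},$$
where $|\cdot|$ is any norm on $\cP$. The elements with $w\in C_c^\infty(\R)$ form a dense subspace $\cD\subset C_c^\infty(\R^N)$.

The function $\Pi(\Lambda)(\zeta P)$ vanishes near the origin, and its Mellin transform is $\Pi(z)(\zeta P)^\sim(z)$. So $(\zeta P)^\sim$ extends meromorphically from $\Re z<2$. It has at most simple poles, at the zeros of $\Pi$, and decays rapidly in vertical strips. Since $r^{2s}T$ commutes with $\Lambda$, formula \eqref{eq:mellin} extends to $\cD$. For $f\in X^\theta$ we set
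$$\widetilde f(\gamma+i\tau)=(\zeta P)^\sim(\gamma+i\tau)+\widehat w(\tau).$$
Multiplication of $\widetilde f$ by $B(\tau)$ defines a bounded operator $\cB:X^s\to X^{s-1}$. If $b=0$, it is $\Lambda-\gamma+a$. Finally, we introduce the forms
$$\kk(f,\varphi)=\int r^{2s-2\gamma}(Tf)\varphi\,dy,\qquad\pp(f,\varphi)=\int r^{2s-2\gamma}Vf\varphi\,dy.$$

\begin{lemma}\label{lem:parseval}
The form $\kk$ extends continuously from $\cD$ to $X^s$, and
\begin{equation}\label{eq:parseval}
\kk(f,\varphi)=\frac1{2\pi}\int m(z)\widetilde f(z)\overline{\widetilde\varphi(z)}\,d\tau,\qquad z=\gamma+i\tau.
\end{equation}
\end{lemma}

\begin{proof}
For $\gamma<2$ this follows from \eqref{eq:mellin}, \eqref{eq:stirling} and Plancherel's theorem. Let $\gamma\ge2$ and $f,\varphi\in\cD$, and put $F=r^{2s}Tf$. We have $2\gamma-2=2s-N<2s$. For $\gamma'\in(2\gamma-2,2s)$, Plancherel's theorem gives
$$\kk(f,\varphi)=\frac1{2\pi i}\int_{\Re z=\gamma'}\widetilde F(z)\widetilde\varphi(2\gamma-z)\,dz.$$
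In the strip $\gamma\le\Re z\le\gamma'$, the second factor has at most simple poles, at $z=2\gamma-2j$ with $2\le2j\le\gamma$. At such a point $\widetilde F$ is a multiple of $\int|x|^{2j-2}Tf\,dx$. This moment is zero, because the Fourier transform of $Tf$ vanishes at the origin to order $2s>2j-2$. We may thus move the contour to $\Re z=\gamma$, which gives \eqref{eq:parseval}.

Continuity follows from \eqref{eq:stirling}. Indeed, a pole of $(\zeta P)^\sim$ on the line $\Re z=\gamma$ is compensated by the double zero of $m$ from Lemma \ref{lem:symbol}.
\end{proof}

\subsection{A Multiplier Inequality}
We call $f\in X^s$ \emph{admissible} if it vanishes for large $r$ and $\pp(f,f)<\infty$. We put
$$\cQ(f)=\frac1{2\pi}\int q(\tau)|\widetilde f(\gamma+i\tau)|^2\,d\tau\ge0.$$

\begin{lemma}\label{lem:mult}
Let $f$ be admissible, and let $\ell$ be a continuous linear functional on $X^{s-1}$. Suppose that
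\begin{equation}\label{eq:weak}
\kk(f,\varphi)+\pp(f,\varphi)=\ell(\varphi)\quad\text{for all admissible }\varphi.
\end{equation}
Then $\cQ(f)\le(a-s)\,\pp(f,f)-\ell(\cB f)$.
\end{lemma}

\begin{proof}
For $0<h<1$ let $f_h(r)=e^{(s-\gamma)h}f(e^hr)$ and $d=f_h-f$. Then $\widetilde{f_h}=e^{(s+i\tau)h}\widetilde f$, and $d/h\to(\Lambda-\gamma+s)f$ in $X^{s-1}$ as $h\to0$. Since $V$ is non-decreasing,
$$\pp(f_h,f_h)=\int r^{2s-2\gamma}V(e^{-h}r)f^2\,dy\le\pp(f,f).$$
So $d$ is admissible, and $2\pp(f,d)\le-\pp(d,d)$. By \eqref{eq:weak},
\begin{equation}\label{eq:diff}
2\ell(d)\le\big[2\kk(f,d)+\kk(d,d)\big]-(\kk+\pp)(d,d).
\end{equation}
The functions $d$ are supported in a fixed ball, $V$ is bounded below, and $r^{s-\gamma}\zeta P\in L^2(dy)$ for $P\in\cP$. Hence \eqref{eq:stirling}, \eqref{eq:parseval} and interpolation give
$$(\kk+\pp)(d,d)\ge c\|d\|_s^2-C\|d\|_0^2\ge-C\|d\|_{s-1}^2\ge-Ch^2.$$
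The bracket in \eqref{eq:diff} equals
$$\frac1{2\pi}\int\Big((e^{2sh}-1)\Re m+2e^{sh}\sin(h\tau)\Im m\Big)|\widetilde f|^2\,d\tau.$$
We divide by $2h$ and let $h\to0$. Dominated convergence applies because $\tau\Im m=O(|\tau|^{2s})$ at infinity. We obtain
\begin{equation}\label{eq:first}
\ell\big((\Lambda-\gamma+s)f\big)\le\frac1{2\pi}\int\Re\big(m\cdot(s-i\tau)\big)|\widetilde f|^2\,d\tau.
\end{equation}
To this we add $a-s$ times \eqref{eq:weak} with $\varphi=f$. If $b=0$, the result is the assertion.

If $b>0$, then $f=r^\gamma w$, and $V$ is bounded and non-positive. Let $\omega=(\partial_y+a_0)^{-1}w\in H^{s+1}$. By truncation, \eqref{eq:weak} also holds for $\varphi=r^\gamma\omega$. For large $y$, the function $\omega$ is a multiple of $e^{-a_0y}$. Since $a_0>s$, it follows that $v=e^{sy}\omega\in H^1(\R)$. Therefore
$$\pp(f,r^\gamma\omega)=\int V\big(vv'+(a_0-s)v^2\big)dy=-\frac12\int v^2\,dV+(a_0-s)\int Vv^2\,dy\le0.$$
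Adding $b$ times \eqref{eq:weak} with $\varphi=r^\gamma\omega$ finishes the proof.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:1}}
Let $u$ be a radial solution with $u(0)=0$. Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Fix also $\eta\in C_c^\infty(-1,2)$ with $\eta=1$ near $[0,1]$. For large $k$ we put $\chi_k=\chi(y-k)$, $\eta_k=\eta(y-k)$ and $u_k=\chi_ku$.

\subsubsection*{Step 1. Decomposition of $u$}
Choose a non-integer $\alpha$ with $\max\{s,\gamma\}<\alpha<2s$. By Lemma \ref{lem:reg}, $u$ is of class $C^\alpha$ near the origin. Its Taylor polynomial there is a polynomial in $r^2$ without constant term. Let $P\in\cP$ be the part of degree at most $\gamma$, and write
$$u=\zeta P+r^\gamma w.$$
As $\rho\to0$, the $C^\alpha$ norm of $(u-P)(\rho\,\cdot)$ on a fixed annulus is $O(\rho^{\gamma+\delta})$ for some $\delta>0$. Summing over dyadic $\rho$ shows that $w$ is of class $H^s$ near $y=-\infty$.

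Since $\gamma>0$ and $u\in L^\infty\cup L^2$, we get $w\in L^2(\R)$. Since $u\in C^\alpha(\R^N)\cup H^s(\R^N)$, we also get
\begin{equation}\label{eq:growth}
E_k:=\|\chi_kw\|_{H^s}^2\le Ce^{\kappa k}
\end{equation}
for some $\kappa>0$. In particular, $u_k=\zeta P+r^\gamma\chi_kw$ is admissible.

\subsubsection*{Step 2. Sign of the potential term}
We claim that $\pp(u_k,u_k)\le0$. This is clear if $V\le0$. Otherwise $u$ is of type (b) by Lemma \ref{lem:reg}, and so $\int Vu^2\,dx=-\|T^{1/2}u\|_{L^2}^2$. If $V\ge0$ almost everywhere, this forces $u=0$. In the remaining case there is $r_0>0$ with $V\le0$ for $r<r_0$ and $V\ge0$ for $r>r_0$. In all cases of Lemma \ref{lem:symbol} we have $2s-2\gamma-N<0$, so the weight $W=\chi_k^2r^{2s-2\gamma-N}$ is non-increasing. Hence
$$|\mathbb S^{N-1}|\,\pp(u_k,u_k)=\int WVu^2\,dx\le W(r_0)\int Vu^2\,dx\le0.$$

\subsubsection*{Step 3. The equation for $u_k$}
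The function $S=r^{2s-\gamma}T(\zeta P)$ is a Schwartz function of $y$. By \eqref{eq:mellin} and approximation of $w$ in $L^2$, we have $r^{2s-\gamma}Tu=S+Aw$ on $\R$. Here we use that $-N<\gamma<2s$. Multiplying \eqref{eq:lin} by $\chi_k$, we find
\begin{equation}\label{eq:l1}
(\kk+\pp)(u_k,r^\gamma\omega)=\big\langle[A,\chi_k]w+(1-\chi_k)S,\ \omega\big\rangle
\end{equation}
for admissible $r^\gamma\omega$. This holds first for compactly supported $\omega$, and then in general because $V$ is bounded near the origin.

If $P_1\in\cP$ is non-zero, then $r^{2s-2\gamma-N}=r^{-2}$, and $\psi=r^{-2}\zeta P_1$ belongs to $C_c^\infty(\R^N)$. The identity $|\mathbb S^{N-1}|\,\kk(f,\zeta P_1)=\int f\,T\psi\,dx$ extends by continuity from $f\in\cD$ to $f\in X^s$. Testing \eqref{eq:lin} with $\psi$ therefore gives
\begin{equation}\label{eq:l2}
|\mathbb S^{N-1}|\,(\kk+\pp)(u_k,\zeta P_1)=-\int(1-\chi_k)u\,T\psi\,dx\longrightarrow0\quad\text{as }k\to\infty.
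\end{equation}

Away from the origin, the convolution kernel of $A$ is smooth and rapidly decreasing. Hence $[A,\chi]$ is the sum of a pseudo-differential operator of order $2s-1$ localized near $[0,1]$ and an operator with kernel in $\mathcal S(\R^2)$. In particular, $[A,\chi_k]w\in H^{1-s}$. So \eqref{eq:l1} and \eqref{eq:l2} show that $u_k$ satisfies \eqref{eq:weak} with a functional $\ell_k$ that is continuous on $X^{s-1}$.

We have $\cB u_k=\cB(\zeta P)+r^\gamma B(\chi_kw)$. The first summand is a fixed element of $\cD$. By \eqref{eq:l1}, \eqref{eq:l2} and $w\in L^2$, the functionals $\ell_k$ tend to zero on such an element. Moreover, $(1-\chi_k)S\to0$ in $H^1$, while $B(\chi_kw)$ is bounded in $H^{-1}$. Lemma \ref{lem:mult} and Step 2 now yield
\begin{equation}\label{eq:Qk}
\cQ(u_k)\le-\big\langle[A,\chi_k]w,\,B(\chi_kw)\big\rangle+o(1).
\end{equation}

\subsubsection*{Step 4. Sign of the commutator}
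The main term in \eqref{eq:Qk} is the quadratic form of $K=-\chi B^*[A,\chi]$, evaluated at $w(\cdot+k)$. The operator $K$ has order $2s$ and principal symbol
$$-\chi\cdot(-i\tau)\cdot\frac1i\,\partial_\tau|\tau|^{2s}\,\chi'=2s\,\chi\chi'\,|\tau|^{2s}\le0.$$
By the sharp G\aa rding inequality \cite[Theorem 18.1.14]{Ho}, an operator of order $2s$ with non-positive principal symbol satisfies $\langle Kv,v\rangle\le C\|v\|^2_{H^{s-1/2}}$. We apply this to $v=\eta\,w(\cdot+k)$. The remainder $K-\eta K\eta$ has its kernel in $\mathcal S(\R^2)$, so it is compact on $L^2$. Since $w(\cdot+k)\to0$ weakly in $L^2$, we arrive at
\begin{equation}\label{eq:key}
\cQ(u_k)\le C\|\eta_kw\|_{H^{s-1/2}}^2+o(1).
\end{equation}

\subsubsection*{Step 5. Conclusion}
We show that the right side of \eqref{eq:key} tends to zero. For $s\le1/2$ this follows from $w\in L^2$. For $s>1/2$, Lemma \ref{lem:symbol} gives $E_k\le C(\cQ(u_k)+1)$. Since $\eta_kw=\eta_k\chi_{k+2}w$, estimate \eqref{eq:key} and interpolation between $L^2$ and $H^s$ lead to
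$$E_k\le\eps E_{k+2}+C_\eps$$
for every $\eps>0$ and all large $k$. We choose $\eps<e^{-2\kappa}$ and iterate. By \eqref{eq:growth}, we obtain $E_k\le C_\eps/(1-\eps)$. Hence $w\in H^s(\R)$, and again $\|\eta_kw\|_{H^{s-1/2}}\to0$.

Thus $\cQ(u_k)\to0$. Since $\chi_kw\to w$ in $L^2$ and $q>0$ almost everywhere, Fatou's lemma gives $(\zeta P)^\sim(\gamma+i\tau)+\widehat w(\tau)=0$ for almost every $\tau$. After multiplication by $\Pi(\gamma+i\tau)$, this says that $\Pi(\Lambda)u=0$. So $u\in\cP$. As $u$ is bounded or square-integrable, we conclude that $u\equiv0$. \hfill$\square$

\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

\subsection{A Winding Number}
We first check that, for some $t>0$,
\begin{equation}\label{eq:turn}
R(0;s,n)=L(s)-L(0)+L(n)-L(n+s)>2\pi.
\end{equation}
We have $L(s)-L(0)\to\pi s/2$ as $t\to\infty$. For fixed $t$, we have $L(n)-L(n+s)\to0$ as $N\to\infty$. This settles the case of $s>4$ and large $N$. If $s,n\ge11$, we take $t=7$ and use
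$$R(0;s,n)\ge R(0;11,11)=\frac\pi2+\sum_{j=1}^{10}\arctan\frac7j-\sum_{j=11}^{21}\arctan\frac7j.$$
The right side exceeds $1.57+9.52-4.68=6.41>2\pi$.

For $0<\sigma<\min\{s,n\}$ put $M(t)=m(-2\sigma+2it)$. Then $M=|M|e^{-iD}$, where $D$ is continuous and odd, and
$$D(t)=L(s+\sigma)-L(\sigma)+L(n-\sigma)-L(n+s-\sigma)\quad\text{for }t>0.$$
By \eqref{eq:turn} and continuity, we can fix a small $\sigma$ and then $t_1>0$ such that $D(t_1)=2\pi+\delta$ with $0<\delta<\pi$. The product formula
$$|\Gamma(\xi+it)|^2=\Gamma(\xi)^2\prod_{j\ge0}\Big(1+\frac{t^2}{(\xi+j)^2}\Big)^{-1}$$
shows that $|M|$ is a strictly increasing function of $|t|$. It tends to infinity by \eqref{eq:stirling}.

We set $g=|M(t_1)|$. For $|t|\ge t_1$, the function $1-g/M$ has positive real part. For $|t|\le t_1$ we write $1-g/M=-(g/M)(1-M/g)$, where the last factor has positive real part. So $1-g/M$ has no zeros, and the increment of its argument along $\R$ is
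\begin{equation}\label{eq:wind}
2D(t_1)+4\arg(1-e^{-i\delta})=2(2\pi+\delta)+2(\pi-\delta)=6\pi.
\end{equation}

\subsection{Completing the Proof of Theorem \ref{thm:2}}
We use the following theorem of Krein \cite{Kr}. If $G\in L^1(\R)$ and $1-\widehat G$ has no real zeros, then $w\mapsto w-\one_{y>0}(G*w)$ is a Fredholm operator on $L^\infty(0,\infty)$. With our convention for $\widehat G$, its index is the winding number of $1-\widehat G(\tau)$ about $0$ as $\tau$ increases.

Let $I$ be the Riesz potential of order $2s$ in $\R^N$. By homogeneity,
$$g\,r^{2\sigma}I(r^{-2s-2\sigma}w)=G*w$$
with a kernel $G\ge0$ on $\R$. Taking $w=e^{i\tau y}$ shows that $G\in L^1$ and $\widehat G(\tau)=g/M(\tau/2)$. For $u=r^{-2\sigma}w$, the equation $u=I(|V|u)$ becomes
\begin{equation}\label{eq:WH}
w-G*\big(\min\{e^{2sy},1\}\,w\big)=0.
\end{equation}
The operator $w\mapsto G*(e^{2sy}\one_{y<0}w)$ is compact on $L^\infty(\R)$, by the Arzel\`a--Ascoli theorem. The operator $w\mapsto w-G*(\one_{y>0}w)$ is triangular on $L^\infty(-\infty,0)\oplus L^\infty(0,\infty)$, with the identity and Krein's operator on the diagonal. By \eqref{eq:wind}, the operator in \eqref{eq:WH} is therefore Fredholm of index $3$. Its kernel has dimension at least $3$.

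For $w$ in this kernel, $u=r^{-2\sigma}w$ tends to zero at infinity. Moreover, $u=I(|V|u)$ with $|Vu|\le Cr^{-2\sigma}(1+r)^{-2s}$. Since $0<\sigma<s$, it follows that $u$ is bounded and continuous, and that it solves \eqref{eq:lin}. \hfill$\square$

\section{Proof of Theorem \ref{thm:3}}\label{sec:thm3}

\subsection{A Shift in Position and Frequency}
We use the variables $\rho=|x|^2/2$ and $\kappa=|\xi|^2/2$, and regard $V$ and $\Phi$ as functions of them. The radial subspace becomes $L^2(0,\infty)$, and the Fourier transform becomes the unitary involution
$$\cF f(\kappa)=\int_0^\infty J_0(2\sqrt{\kappa\rho})f(\rho)\,d\rho.$$
The shift $S_hf(\rho)=f(\rho+h)$ moves mass towards the origin. The following identity shows that it does so in frequency as well.

\begin{lemma}\label{lem:shift}
For $f\in L^2(0,\infty)$ and $h,K>0$,
$$\int_K^\infty\big(|\cF f|^2-|\cF S_hf|^2\big)d\kappa=\int_0^h\Big(f(t)-\int_0^K\cF S_tf\,d\kappa\Big)^2dt.$$
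\end{lemma}

\begin{proof}
Both sides are continuous on $L^2$. So we may assume that $f$ is a linear combination of functions $e^{-\lambda\rho}$ with $\lambda>0$. Since $\cF e^{-\lambda\rho}=\lambda^{-1}e^{-\kappa/\lambda}$, we have
$$\partial_t\cF S_tf(\kappa)=-\int_\kappa^\infty\cF S_tf,\qquad\int_0^\infty\cF S_tf=f(t).$$
Hence $\partial_t\int_K^\infty|\cF S_tf|^2=-\big(\int_K^\infty\cF S_tf\big)^2$. Now integrate in $t$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:3}}
We may assume that the eigenvalue is $0$. Let $\mathfrak h$ be the quadratic form of the operator, and choose $E\ge0$ with $V\ge-E$. For a normalized radial eigenfunction $u$, put
$$d_h=S_hu-u,\qquad\mu(h)=\int_0^hu^2\,d\rho,\qquad\bar u(h)=\frac1h\int_0^hu\,d\rho,$$
and
$$\delta(h)=\int_{(0,\infty)}\int_0^h\Big(u(t)-\int_0^K\cF S_tu\Big)^2dt\,d\Phi(K).$$
The constants below do not depend on $u$.

The shift does not increase $\int(V+E)u^2$. By Lemma \ref{lem:shift}, it lowers $\int\Phi|\cF u|^2$ by at least $\delta(h)$. So $S_hu$ lies in the form domain, and the eigenvalue equation gives
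\begin{equation}\label{eq:p1}
\mathfrak h(d_h)=\mathfrak h(S_hu)\le E\mu(h)-\delta(h).
\end{equation}
Choose $K_0$ with $\Phi(K_0)\ge3E+2$. Then
\begin{equation}\label{eq:p2}
\mathfrak h(d_h)\ge2(E+1)\|d_h\|^2-(3E+2)\|\one_{\kappa<K_0}\cF d_h\|^2.
\end{equation}
To bound the last term, let $\varphi=\cF\psi$, where $\|\psi\|=1$ and $\psi$ is supported in $[0,K_0]$. Then $|\varphi|\le\sqrt{K_0}$. Moreover, $\varphi'=-\cF\big(\int_\kappa^\infty\psi\big)$ by Bessel's equation, so $\|\varphi'\|\le K_0$. Consequently,
$$\Big|\int d_h\varphi\Big|=\Big|\int_h^\infty u(\rho)\big(\varphi(\rho-h)-\varphi(\rho)\big)d\rho-\int_0^hu\varphi\Big|\le K_0h+\sqrt{K_0h\mu(h)}.$$
Together with \eqref{eq:p1} and \eqref{eq:p2}, this gives, for small $h$,
\begin{equation}\label{eq:p3}
\delta(h)+2(E+1)\|d_h\|^2\le(E+1)\mu(h)+Ch^2.
\end{equation}
In particular,
$$\mu(h)-h\bar u(h)^2=\frac1h\int_0^h\int_0^{h-t}d_t(\rho)^2\,d\rho\,dt\le\frac12\mu(h)+Ch^2.$$
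We insert the resulting bound on $\mu(h)$ into \eqref{eq:p3} and apply Jensen's inequality. This yields
\begin{equation}\label{eq:p4}
\int\Big(\bar u(h)-\frac1h\int_0^h\!\!\int_0^K\cF S_tu\,d\kappa\,dt\Big)^2d\Phi(K)\le\frac{\delta(h)}h\le C\big(\bar u(h)^2+h\big).
\end{equation}

Suppose that one of the two assertions of the theorem fails. Then there are $h_j\to0$ and normalized eigenfunctions $u_j$, in a fixed space of dimension at most two, with $\bar u_j(h_j)\to0$. Along a subsequence, $u_j\to u$ in $L^2$ with $\|u\|=1$. By \eqref{eq:p4} and Fatou's lemma, $\int_0^K\cF u=0$ for $d\Phi$-almost every $K$. Such $K$ are dense, because $\Phi$ is strictly increasing. Hence $u=0$, which is a contradiction. \hfill$\square$

\appendix

\section{Regularity Estimates}

\begin{lemma}\label{lem:reg}
Let $s>0$, let $V$ satisfy {\rm(V)}, and let $u$ be a solution of \eqref{eq:lin}.
\begin{enumerate}
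\item For every non-integer $\alpha\in(0,2s)$, the function $u$ is of class $C^\alpha$ near the origin. If $u$ is of type {\rm(a)}, then $\|u\|_{C^\alpha(\R^N)}<\infty$.
\item If $u$ is of type {\rm(a)} and $\lambda=\lim_{r\to\infty}V(r)>0$, then $u\in H^{2s}(\R^N)$. In particular, $u$ is of type {\rm(b)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(\R^N)$ equal $1$ near the origin.

(1) The multiplier $\theta(\xi)|\xi|^{2s}$ has a smooth kernel, all of whose derivatives are $O((1+r)^{-N-2s})$. So it maps $u$ to a function with bounded derivatives of all orders. The remaining part of $T$ is an elliptic pseudo-differential operator of order $2s$. Near the origin $V$ is bounded. Iterating interior $L^p$ regularity, we find that $u$ has $2s$ derivatives in $L^p$ there, for every $p<\infty$. For type (a), this holds uniformly on all unit balls. The claim follows by Sobolev embedding.

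(2) Decompose $(|\xi|^{2s}+\lambda)^{-1}-\lambda^{-1}\theta(\xi)$ into smooth pieces supported where $|\xi|\sim2^j$, $j\in\mathbb Z$. By scaling, their inverse Fourier transforms have $L^1$ norms $O(2^{-2s|j|})$. Hence $(T+\lambda)^{-1}$ is convolution with some $G_\lambda\in L^1$. Since $u$ is bounded, the equation may be tested with $G_\lambda*\varphi$ for $\varphi\in C_c^\infty$. This gives $u=G_\lambda*((\lambda-V)u)$.

Write $\lambda-V=W_1+W_2$, where $\|G_\lambda\|_{L^1}\|W_1\|_{L^\infty}<1$ and $W_2$ is bounded with compact support. Then
$$u-G_\lambda*(W_1u)=G_\lambda*(W_2u)\in L^2\cap L^\infty.$$
The Neumann series for this equation converges in both $L^\infty$ and $L^2$. Thus $u\in L^2$, and $Tu=-Vu\in L^2$.
\end{proof}

\end{document}
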